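\documentclass[10pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[1]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\amb}{\mathrm{amb}}
\newcommand{\van}{\mathrm{van}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Givental's Cone and Quadric Surface Bundles]{Givental's Lagrangian Cone and the Rationality of Quadric Surface Bundles}
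\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex fourfold fibred in quadric surfaces over $\PP^2$, with discriminant of degree at least eight, is rational if and only if the fibration has a rational section. The same holds over any rational surface if the discriminant is sufficiently positive. This determines all the rational members of the family in which Hassett, Pirutka and Tschinkel found both rational and irrational fourfolds. The obstruction is a lattice, cut out of topological $K$-theory by the behaviour of Givental's cone near $z=0$.
\end{abstract}

\maketitle

\section{Introduction}

Givental's Lagrangian cone $\cL$ records the genus-zero Gromov--Witten invariants of a smooth projective variety. Coates \cite{Co} obtained it by $S^1$-localization on a graph space, and proposed that the space $\cH$ containing it be viewed as equivariant Floer homology of the loop space. That picture suggests a lattice. The regularized Euler class of the positive normal bundle to the constant loops is essentially the inverse of the Gamma class, and the Gamma class embeds topological $K$-theory in the space of flat sections of the quantum connection \cite{I2,KKP,GGI}. In this paper we use the lattice to settle a question in birational geometry.

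We work over $\CC$. Let $S$ be a smooth projective rational surface, $V$ a vector bundle of rank four on $S$, and $h$ the class of $\cO(1)$ on the bundle $\PP(V)$ of lines in $V$. A \emph{smooth quadric surface bundle} $\pi:X\to S$ is a smooth divisor $X\subset\PP(V)$ of class $2h+\lambda$, with $\lambda\in\operatorname{Pic}S$. Its discriminant has class $2\delta$, where $\delta=2\lambda-c_1(V)$.

\begin{theorem}\label{thm:main}
Suppose that $\delta$ and $K_S+\delta$ are nef and big. The following are equivalent:
\begin{enumerate}
\item $X$ is rational;
\item some Hodge class in $H^4(X;\ZZ)$ has odd degree on the fibres of $\pi$;
\item $\pi$ has a rational section.
\end{enumerate}
\end{theorem}

For $S=\PP^2$ the hypothesis says that the discriminant has degree at least eight. It holds for every smooth hypersurface of bidegree $(m,2)$ in $\PP^2\times\PP^3$ with $m\geq2$. The statement is false in degree six \cite{ABBV}.

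The implications $(2)\Rightarrow(3)\Rightarrow(1)$ are known. Hassett, Pirutka and Tschinkel \cite{HPT} used them to find a dense set of rational hypersurfaces of bidegree $(2,2)$, and proved that the very general one is not stably rational. Schreieder \cite{Sch} extended the latter result to nearly all types of quadric surface bundle over $\PP^2$. These specialization arguments do not decide a given smooth fourfold. Theorem \ref{thm:main} shows that the known rational members are the only ones.

Here is the idea. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} split quantum cohomology into \emph{atoms}, according to the eigenvalues of the Euler field. By Iritani's blow-up theorem \cite{I3}, the atoms of a rational fourfold come from points, curves and surfaces. This cannot prove Theorem \ref{thm:main} as it stands, because the large atom of $X$ looks like that of the discriminant double cover of $S$ whether or not $\pi$ has a section. The difference is a Brauer class of order two, which is invisible rationally. We therefore filter the $K$-theory lattice by the rate of growth of flat sections as $z\to0$. For a rational fourfold each graded piece turns out to be the $K$-theory of a point, a curve or a surface, together with its Euler form and Hodge structure. The structure sheaf of that surface then supplies the Hodge class in (2).

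Several of the ingredients are due to others. Iritani conjectured that the blow-up decomposition is analytic and compatible with Orlov's decomposition (see \cite{I4}); we need a form of this, Theorem \ref{thm:blowup}, and prove it. The asymptotic calculation in its proof is close to those of Milanov--Xia \cite{MX} and Shen--Shoemaker \cite{ShS}. Gevrey estimates were used to prove convergence in \cite{I1,CI}. Section \ref{sec:growth} adapts the mutation formalism of \cite{GGI,SS}. The lattice in Section \ref{sec:lattice} is the topological $K$-theory, in the manner of \cite{AT}, of Kuznetsov's component \cite{Ku}. Gu\'er\'e \cite{Gu}, following work of OpenAI on cubic fourfolds, has shown that Iritani's theorem is in part compatible with integral Hodge structures, and has applied this to cubic and Verra fourfolds.

Section \ref{sec:cone} defines the graded pieces. Section \ref{sec:blowup} follows them through a blow-up. Section \ref{sec:quadric} computes one of them for $X$ and proves Theorem \ref{thm:main}. The estimates that make Iritani's formal theorem analytic are in the Appendix.

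\section{Givental's Cone and the Gamma Lattice}\label{sec:cone}

\subsection{Gromov--Witten invariants}

Let $Y$ be a smooth projective variety of dimension $n$. Write $H(Y)$ for its even cohomology with complex coefficients, $(\cdot,\cdot)$ for the Poincar\'e pairing, $\deg$ for complex degree, and $\mu=\deg-n/2$. For $\tau\in H(Y)$ let $\tau_k$ be the part of degree $k$, and put $\tau'=\sum_{k\geq2}\tau_k$. The big quantum product is
\[
(a\star_\tau b,c)=\sum_{d}\sum_{m\geq0}\frac{e^{\tau_1\cdot d}}{m!}
\langle a,b,c,\tau',\ldots,\tau'\rangle_{0,m+3,d}.
\]
Fix an ample class $\omega$. For $d\neq0$ the coefficient of $e^{\tau_1\cdot d}$ is a polynomial in $\tau'$ of degree $O(\omega\cdot d)$. We call $Y$ \emph{convergent} if its coefficients are bounded by $C^{\omega\cdot d}$ for some $C$. The open domain of absolute convergence $B_Y\subset H(Y)$ is then non-empty. It is contractible, as it retracts onto its convex slice $\tau'=0$.

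Let $E=c_1(Y)+\sum_k(1-k)\tau_k$ be the Euler field and $U=E\star_\tau$. The quantum connection
\[
\nabla_a=\partial_a+z^{-1}a\star,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}U+\mu
\]
is flat. In particular
\begin{equation}\label{eq:dU}
\partial_aU=a\star{}+[a\star,\mu].
\end{equation}
Let $L(\tau,z)=e^{-\tau/z}+(\text{terms with }d\neq0)$ be the standard fundamental solution of the $\nabla_a$, made from two-point descendants. The tangent spaces to $\cL$ are $L(\tau,-z)^{-1}\cH_+$, where $\cH_+=H(Y)[z]$. We have $(L(\tau,-z)a,L(\tau,z)b)=(a,b)$.

Let $K(Y)$ be $K^0_{\mathrm{top}}(Y)$ modulo torsion, with its Euler form $\chi$. Put $\Ch=\sum_k(2\pi\ii)^k\ch_k$ and $\hG_Y=\prod\Gamma(1+x_i)$, where the $x_i$ are the Chern roots of $TY$. The formula
\[
s_F(\tau,z)=L(\tau,z)\,z^{-\mu}z^{c_1(Y)}\,\hG_Y\Ch(F)
\]
identifies $K(Y)_\CC$ with the flat sections of $\nabla$, and \cite[Section 2]{I2}
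\begin{equation}\label{eq:euler}
\big(s_G(\tau,e^{\pi\ii}z),s_F(\tau,z)\big)=(2\pi)^n\chi(F,G).
\end{equation}

\subsection{Limit points}\label{sec:limit}

A \emph{limit point} for $Y$ is a pair $(A,\tau^\circ)$, with $A$ an integral divisor class, of one of two kinds:
\begin{itemize}
\item[(i)] $A$ is ample and $\tau^\circ\in H(Y)$ is arbitrary;
\item[(ii)] $A$ is nef, $NA+c_1(Y)$ is ample for some $N$, and $\tau^\circ=0$.
\end{itemize}
The substitution $\tau=\tau^\circ+A\log\epsilon+t$ gives a product over $\CC[\![\epsilon,t]\!]$. At the origin $\epsilon=t=0$ only classes with $A\cdot d=0$ contribute.

\begin{lemma}\label{lem:conv}
$Y$ is convergent if and only if this power series converges near the origin. In that case $\tau\in B_Y$ for small $\epsilon>0$ and small $t$.
\end{lemma}

\begin{proof}
In case (i) the coefficient of $\epsilon^k$ is a polynomial of degree $O(k)$ in $t'$ and $e^{\pm t_1}$. In case (ii) the dimension axiom shows that a class $d$ contributing to $\epsilon^kt'^m$ has $c_1\cdot d=O(|m|+1)$, and hence $\omega\cdot d=O(k+|m|+1)$. The coefficient of $\epsilon^kt'^m$ is thus a Laurent polynomial of that degree in $e^{t_1}$. This gives the forward implication and the last statement. For the converse, use Cauchy's estimates and the fact that a Laurent polynomial of degree $N$, bounded by $1$ on a fixed open set, has coefficients at most $C^N$. Both $k$ and $|m|$ are $O(\omega\cdot d)$.
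\end{proof}

We can write $L=R\,\epsilon^{-A/z}L^\circ(z)$. Here $L^\circ$ is the part of $L(\tau^\circ,z)$ with $A\cdot d=0$, and $R=1+O(z^{-1})$ is the unique solution in $\operatorname{End}H(Y)[z^{-1}][\![\epsilon,t]\!]$ of
\begin{equation}\label{eq:R}
z\partial_aR=-a\star R,\qquad z\epsilon\partial_\epsilon R=-A\star R+RA,\qquad R|_{\epsilon=t=0}=1.
\end{equation}
Using $L^\circ$ in place of $L$ gives the flat sections $s_F^\circ(z)$ of $\nabla_{z\partial_z}$ at the origin. They also satisfy \eqref{eq:euler}. In case (ii), let $v$ be homogeneous and let $v_d(z)$ be the contribution of the class $d$ to $L^\circ(z)^{-1}v$. Homogeneity gives
\begin{equation}\label{eq:test}
(s_F^\circ(z),v)=z^{\deg v-n/2}\int_Yz^{c_1(Y)}\hG_Y\Ch(F)\sum_dz^{-c_1\cdot d}\,v_d(-1).
\end{equation}

\subsection{Lattices}

By a \emph{lattice} we mean a free abelian group of finite rank with a weight-zero Hodge structure and a compatible unimodular bilinear form $\chi$, not necessarily symmetric. Isomorphisms preserve both structures. The group $K(Y)$ is a lattice, with Hodge structure given by the Chern character.

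A sublattice $K'\subset K$ is \emph{admissible} if it is a sub-Hodge structure and $\chi|_{K'}$ is unimodular. The left and right orthogonals of $K'$ then map bijectively to $K/K'$ and induce the same form on it, so $K/K'$ is a lattice. Its admissible sublattices correspond to those of $K$ which contain $K'$. A filtration of $K_\CC$ is admissible if each step is spanned by an admissible sublattice.

Suppose that $K=\bigoplus K_i$ is a sum of sub-Hodge structures and that $\chi$ is block triangular in some order. Then every partial sum $K_I$ is admissible, and for $j\notin I$
\begin{equation}\label{eq:schur}
K_{I\cup\{j\}}/K_I\cong K_j.
\end{equation}
Indeed the Gram matrix of the quotient is inverse to the $(j,j)$ block of the inverse Gram matrix of $K_{I\cup\{j\}}$, and that Gram matrix is block triangular.

\subsection{The growth filtration}\label{sec:growth}

Fix $\tau$. A ray $\arg z=\theta$ is \emph{good} if the numbers $\operatorname{Re}(ue^{-\ii\theta})$ are distinct as $u$ runs over the distinct eigenvalues of $U$. The \emph{growth filtration} of $K(Y)_\CC$ on this ray is the filtration by the rate $\limsup_{z\to0}|z|\log|s_F(\tau,z)|$.

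For a good ray there is a decomposition $K(Y)_\CC=\bigoplus_uW_u$, with $\dim W_u$ the multiplicity of $u$, such that
\begin{equation}\label{eq:W}
\log|s_F|=-\operatorname{Re}(u/z)+o(1/|z|)\qquad(0\neq F\in W_u,\quad\theta\leq\arg z\leq\theta+\pi).
\end{equation}
This follows from the splitting lemma \cite[Chapters 3 and 8]{Ba}: a formal gauge transformation makes the connection block diagonal according to the eigenvalues, and it is Borel summable in every direction other than the $\arg(u-u')$. By \eqref{eq:euler}, $\chi(W_u,W_{u'})=0$ whenever $\operatorname{Re}((u'-u)e^{-\ii\theta})<0$. All this applies equally to the sections $s_F^\circ$.

Call $\tau\in B_Y$ \emph{generic} if $U$ has the largest possible number of distinct eigenvalues. The generic points form a connected dense open set.

\begin{lemma}\label{lem:indep}
If the growth filtration is admissible for one generic $\tau$ and one good ray, then it is admissible for all. In that case $K(Y)=\bigoplus_u(W_u\cap K(Y))$, and the unordered list of graded pieces is independent of the choices, up to isomorphism.
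\end{lemma}

\begin{proof}
Fix $\tau$. On either edge of the sector in \eqref{eq:W}, the space $W_u$ is the left or right orthogonal of one step of the filtration inside the next. So admissibility on one edge implies that the $W_u$ decompose $K(Y)$ into sub-Hodge structures. On any good ray of the sector the filtration consists of partial sums of the $W_u$. It is therefore admissible, and has the same pieces by \eqref{eq:schur}. A chain of sectors reaches every good ray.

Now fix the ray. Moving from $\tau$ to a nearby point $\tilde\tau$ changes $|s_F|$ by a factor of at most $e^{C|\tau-\tilde\tau|/|z|}$. The filtration is thus locally constant on the set of generic points.
\end{proof}

We say that $Y$ is \emph{tame} if it is convergent and satisfies the hypothesis of Lemma \ref{lem:indep}. The graded pieces are then the \emph{lattice atoms} of $Y$.

\section{The Blow-up Calculation}\label{sec:blowup}

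\subsection{Iritani's theorem}

Let $\varphi:\tY\to Y$ be the blow-up along a smooth connected subvariety $\iota:Z\to Y$ of codimension $r=\sigma+1\geq2$. Let $j:D\to\tY$ be the exceptional divisor and $p=-D|_D$. Let $\nu_1,\ldots,\nu_r$ be the Chern roots of the normal bundle $N$ of $Z$. We omit pull-back from $Z$ to $D$ from the notation. For $k\in\ZZ$ put
\[
u_k=\sigma e^{-\pi\ii(2k+1)/\sigma},\qquad b_k=\frac{\pi\ii(2k+1)}{\sigma}\,c_1(N).
\]
Let $A$ be ample on $Y$. Then $(\varphi^*A,0)$ is a limit point for $\tY$.

\begin{theorem*}[Iritani {\cite[Theorems 1.1 and 5.18]{I3}}]
Let $Y'$ be the disjoint union of $Y$ and copies $Z_0,\ldots,Z_{\sigma-1}$ of $Z$. There are a limit point $(A,\tau^\circ)$ for $Y'$, an invertible formal change of variables $(\epsilon,t)\mapsto(\epsilon,\bar t)$ fixing the origin, and an isomorphism
\[
\Psi\in\operatorname{Hom}\big(H(\tY),H(Y')\big)[\![z]\!][\![\epsilon,t]\!]
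\]
of the quantum connections in the directions $z,\epsilon,t$, with $(\Psi(-z)a,\Psi(z)b)=(a,b)$. Write $\Psi^\circ=\Psi|_{\epsilon=t=0}$.
\begin{itemize}
\item[(a)] Modulo classes of degree at least two, $\tau^\circ$ is $0$ on $Y$ and $u_k+b_k$ on $Z_k$.
\item[(b)] For homogeneous $\alpha$ and $\gamma$, the $Y$-component of $\Psi^\circ\varphi^*\alpha$ is $\alpha+\cdots$, and the $Z_k$-component of $\Psi^\circ j_*\gamma$ is a fixed non-zero multiple of $\gamma+\cdots$. The omitted terms have higher degree, where $\deg z=1$.
\end{itemize}
\end{theorem*}

Iritani works with Novikov variables $Q$ for $Y$ and a root of a variable $\mathfrak q$ for the exceptional line. His data are homogeneous, so we may set that root equal to $1$. We have also put $Q^d=\epsilon^{A\cdot d}$ and restricted to even classes.

\begin{theorem}\label{thm:blowup}
$\tY$ is tame if and only if $Y$ and $Z$ are tame. Its lattice atoms are then those of $Y$ together with $r-1$ copies of those of $Z$.
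\end{theorem}

\subsection{The Proof of Theorem \ref{thm:blowup}}

By the Proposition in the Appendix, $\tY$ is convergent if and only if $Y$ and $Z$ are. Assume that all three are. Choose a small general $\theta$. The Borel sum of $\Psi^\circ$ in direction $\theta$ carries $s_F^\circ$ to $s^\circ_{\Phi F}$, for a linear isomorphism
\[
\Phi:K(\tY)_\CC\to K(Y)_\CC\oplus\bigoplus_kK(Z_k)_\CC.
\]
The Proposition also says that $\Phi$ matches the growth filtrations for all small $(\epsilon,t)$. We compute the map induced by $\Phi$ on graded pieces at the origin, where the summands on the right have distinct rates.

Call $\varphi^*\alpha$ and $j_*\gamma$ \emph{test classes}. By (a), (b) and compatibility with the pairing, a component $G'\in K(Z_k)_\CC$ of $\Phi F$ contributes to $(s_F^\circ,j_*\gamma)$ a fixed non-zero multiple of
\begin{equation}\label{eq:lead}
e^{-u_k/z}z^{\deg\gamma-\dim Z/2}\Big(\int_Z\gamma\,e^{-b_k}z^{c_1(Z)}\hG_Z\Ch(G')+o(1)\Big).
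\end{equation}
A component in $K(Y)_\CC$ contributes in the same way to $(s_F^\circ,\varphi^*\alpha)$, with $u_k$ and $b_k$ replaced by zero. Pairings with test classes therefore determine the fastest-growing non-zero component of $\Phi F$.

At the origin only multiples of the exceptional line contribute. Their moduli spaces are bundles over $Z$. The equivariant mirror theorem for $\cO(-1)\to\PP^{r-1}$ \cite{Gi2,CG}, in which the mirror map is trivial, gives
\[
(j_*\gamma)_d=j_*\Big(\gamma\,\frac{\prod_{m=1}^{d}(-p-mz)}{\prod_i\prod_{m=1}^d(p+\nu_i+mz)}\Big),\qquad
(\varphi^*\alpha)_d=j_*\Big(\iota^*\alpha\,\frac{\prod_{m=1}^{d-1}(-p-mz)}{\prod_i\prod_{m=1}^d(p+\nu_i+mz)}\Big)
\]
for $d\geq1$. We insert these in \eqref{eq:test}. Note that $\hG_{\tY}|_D=\hG_Z\,\Gamma(1-p)\prod_i\Gamma(1+p+\nu_i)$, and that the push-forward of $f(p)$ to $Z$ is the sum of the residues of $f(p)/\prod_i(p+\nu_i)$ near $p=0$. The term of degree $d$ becomes a residue near $s=-d$, where $s=p-d$. We treat the $\nu_i$ as small complex numbers and then expand in them.

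\subsubsection*{Case 1: $F=j_*(G\otimes\cO(kp))$ with $G\in K(Z)$}
Here $k$ is one of the $\sigma$ consecutive integers with $|\pi(2k+1)/\sigma+\theta|<\pi$. Put $w=z^{-\sigma}e^{-\pi\ii(2k+1)}$, so that $\sigma w^{1/\sigma}=u_k/z$ and $|\arg w|<\sigma\pi$. Let
\[
M_a(w)=\sum_{d\geq0}\Res_{s\approx-d}\frac{\prod_i\Gamma(s+\nu_i)}{\Gamma(s+a)}\,w^{-s}.
\]
We have $\Ch(F)|_D=\Ch(G)e^{2\pi\ii kp}(1-e^{2\pi\ii p})$ and $\Gamma(1-s)(1-e^{2\pi\ii s})=-2\pi\ii e^{\pi\ii s}/\Gamma(s)$. Hence
\begin{align*}
(s_F^\circ,j_*\gamma)&=-2\pi\ii\,z^{\deg\gamma+1-n/2}\int_Z\gamma\,z^{c_1(Z)+c_1(N)}\hG_Z\Ch(G)\,M_0(w),\\
(s_F^\circ,\varphi^*\alpha)&=2\pi\ii\,z^{\deg\alpha-n/2}\int_Z\iota^*\alpha\,z^{c_1(Z)+c_1(N)}\hG_Z\Ch(G)\,M_1(w).
\end{align*}
The function $M_a$ is a Meijer function $G^{r,0}_{1,r}$. Barnes's asymptotic formula \cite[Section 5.7]{Lu} says that
\[
M_a(w)=C_\sigma\,e^{-\sigma w^{1/\sigma}}w^{(\sum\nu_i-a+(1-\sigma)/2)/\sigma}\big(1+O(w^{-1/\sigma})\big)
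\]
as $w\to\infty$ with $|\arg w|\leq\sigma\pi$, locally uniformly in the $\nu_i$, where $C_\sigma\neq0$. So all test pairings grow at most at the rate of $e^{-u_k/z}$. Since $w^{c_1(N)/\sigma}=z^{-c_1(N)}e^{-b_k}$, the first pairing has the form \eqref{eq:lead} with $G'=G$. Reducing $k$ modulo $\sigma$ changes $b_k$ by a multiple of $2\pi\ii c_1(N)$. Thus the leading component of $\Phi F$ lies on $Z_{k\bmod\sigma}$, and equals $G$ up to a fixed non-zero scalar and a twist by a fixed power of $\det N$.

\subsubsection*{Case 2: $F=\varphi^*G$ with $G\in K(Y)$}
Put $f(s)=\Gamma(-s)\prod_i\Gamma(s+\nu_i)\,z^{\sigma s}$. Then
\begin{equation}\label{eq:push}
\varphi_*\big(z^{c_1(\tY)}\hG_{\tY}\big)=z^{c_1(Y)}\Big(\hG_Y+\iota_*\big(\hG_Z\Res_{s\approx0}f\big)\Big).
\end{equation}
To see this, recall that $T\tY-\varphi^*TY=-j_*(N/\cO(-p))$. By Riemann--Roch without denominators, \eqref{eq:push} holds with some universal series in the $\nu_i$ in place of the residue. The series can be computed by torus localization on the blow-up of $\CC^r$ at the origin. The fixed points upstairs give the residues of $f$ at $s=-\nu_i$, and the origin gives $\prod_i\Gamma(\nu_i)=-\Res_{s=0}f$.

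Adding the terms with $d\geq1$, we obtain
\[
(s_F^\circ,\varphi^*\alpha)=z^{\deg\alpha-n/2}\int_Y\alpha\,z^{c_1(Y)}\Ch(G)\Big(\hG_Y+\iota_*\Big(\hG_Z\sum_{d\geq0}\Res_{s\approx-d}f\Big)\Big).
\]
The sum of residues is $\frac1{2\pi\ii}\int_{\operatorname{Re}s=1/2}f\,ds$. This integral converges because $\theta$ is small, and it is $O(|z|^{\sigma/2})$. The pairing with $j_*\gamma$ is given by the same integral with $\Gamma(1-s)$ in place of $\Gamma(-s)$, so it has moderate growth. The leading component of $\Phi F$ is therefore $G\in K(Y)$.

\medskip

By Orlov's blow-up formula in topological $K$-theory, $K(\tY)$ is the direct sum of the copy of $K(Y)$ in Case 2 and the $\sigma$ copies of $K(Z)$ in Case 1. These are embeddings of lattices, and $\chi$ is block triangular. The two cases and \eqref{eq:schur} show that the growth filtration at the origin is admissible, with pieces $K(Y),K(Z),\ldots,K(Z)$. On each piece $\Phi$ is a scalar multiple of an isomorphism of lattices.

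Fix a small $\epsilon>0$. The map $t\mapsto\bar t$ is a local biholomorphism, so we can choose $t$ to give generic points for $\tY$, $Y$ and all the $Z_k$. We then perturb $\theta$ so that the ray is good. The growth filtration of $\tY$ there refines the one at the origin. On the pieces just found it induces the growth filtrations of $Y$ and the $Z_k$. It is admissible exactly when these are, and then its pieces are theirs. \qed

\subsection{Rational fourfolds}

\begin{corollary*}
A smooth projective rational fourfold is tame. Each of its lattice atoms is isomorphic to $K(\Sigma)$, where $\Sigma$ is a point, a smooth projective curve or a smooth projective surface.
\end{corollary*}

\begin{proof}
Projective spaces are convergent \cite{I1}. At $\tau\in H^2$ their eigenvalues are simple, and the $W_u$ are spanned by the members of a full exceptional collection \cite[Section 5]{GGI}. So they are tame, with all atoms $K(\mathrm{pt})$.

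A point, a curve of positive genus, or a surface with nef canonical class has classical quantum product, by the dimension axiom. It is tame with a single atom, its whole $K$-group.

Let $C$ be a curve of positive genus. On $C\times\PP^1$ only the class $f$ of a ruling contributes, and $f\star f=0$. The quotient of the algebra by $f$ has dimension two, so there are at most two eigenvalues. For $\tau\in H^2$ the connection and the sections $s_F$ are tensor products of those of the factors. Hence $C\times\PP^1$ is tame, with two atoms $K(C)$.

Every surface is birational to $\PP^2$, to some $C\times\PP^1$, or to a surface with nef canonical class. By Theorem \ref{thm:blowup}, all surfaces are tame with atoms of the stated form. Now join the fourfold to $\PP^4$ by smooth projective blow-ups and blow-downs \cite{AKMW}, and apply Theorem \ref{thm:blowup} at each step.
\end{proof}

\section{The Quadric Bundle Calculation}\label{sec:quadric}

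Let $\pi:X\to S$ be as in Theorem \ref{thm:main}. We omit $\pi^*$ from the notation and put
\[
y=2h+\lambda,\qquad\kappa=K_S+\delta,\qquad\text{so that}\quad c_1(X)=y-\kappa.
\]
We use the limit point $(A,0)$, with $A$ ample on $S$. At its origin only curves in the fibres of $\pi$ contribute.

\subsection{Classical and fibrewise quantum cohomology}

We have $R\pi_*\cO_X=\cO_S$, so $h^{i,0}(X)=0$ for $i>0$. Also $R\pi_*(\Omega^1_{\PP(V)/S}|_X)=\cO_S[-1]$ and $R\pi_*\cO_X(-y)=\cO_S(-\delta)[-2]$. By the cotangent and conormal sequences, $R\pi_*\Omega^1_X$ is an iterated extension of $\Omega^1_S$, $\cO_S[-1]$ and $\cO_S(-\delta)[-1]$. Since $\delta$ is nef and big, $\cO_S(-\delta)$ has only $H^2$. Therefore
\begin{equation}\label{eq:hodge}
b_2(X)=b_2(S)+1,\qquad H^{\mathrm{odd}}(X;\CC)=0,\qquad h^{3,1}(X)=1+\tfrac12\,\delta\cdot\kappa.
\end{equation}
Computing $c_4(X)$ by adjunction gives
\begin{equation}\label{eq:e}
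e(X)=4e(S)+2\delta\cdot(2\delta+K_S).
\end{equation}

Let $H_\amb\subset H(X)$ be the free $H(S)$-module on $1,h,h^2$. The pairing is non-degenerate on $H_\amb$, which contains $H^2(X)$. Its orthogonal complement $H_\van$ thus lies in $H^4(X)$.

Let $v_1,\ldots,v_4$ be the Chern roots of $V$. For fibre classes and $\tau=h\log q$, the equivariant mirror theorem for a quadric in $\PP^3$ \cite{Gi1} gives
\begin{equation}\label{eq:J}
J=L^{-1}1=q^{h/z}\sum_{d\geq0}q^d\,\frac{\prod_{m=1}^{2d}(y+mz)}{\prod_i\prod_{m=1}^d(h+v_i+mz)}.
\end{equation}
Classes from $S$ act by cup product and commute with $L$. As $\dim S=2$, the polynomial $\prod_i(h+v_i)$ equals $y\,g(y)$, where $g\in H(S)[y]$ is a cubic divisible by $y$. The class $g(y)\in H^6(X)$ vanishes, because it is orthogonal to $H^2(X)$. With $\hat y=2zq\partial_q+\lambda$, formula \eqref{eq:J} gives $g(\hat y)J=q(\hat y+z)J$. So at the origin $H_\amb$ is the subalgebra
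\[
H(S)[y]/(g(y)-y),\qquad g(y)-y\equiv y\,(y^2/16-1)\mod H^{>0}(S).
\]
Quantum multiplication by $H_\amb$ preserves $H_\van$. For degree reasons, $y$ and $H^{>0}(S)$ annihilate $H_\van$.

It follows that at the origin $U=(y-\kappa)\star$ has eigenvalues $4,0,-4$, and that $\pm4$ each have multiplicity $\dim H(S)$. Let $P$ be the spectral projector for the eigenvalue $0$. Then $Py=0$, and $H(S)\oplus H_\van$ is a complement to $\ker P$.

\subsection{The middle eigenvalue does not split}

\begin{lemma}\label{lem:split}
Suppose that $X$ is convergent. For all small $(\epsilon,t)$, the operator $U$ has only one eigenvalue near $0$.
\end{lemma}

\begin{proof}
Extend $P$ to nearby points as the projector for the eigenvalues near $0$. It is quantum multiplication by an idempotent. Put $\bar u=\tr(PU)/\rk P$ and $f=\tr\big(P(U-\bar u)^N\big)$ with $N\geq1$. We must show that $f=0$.

The commutator in \eqref{eq:dU} does not contribute to the derivative of the trace of a function of $U$. Hence $f$ is annihilated by the unit vector field and by all vector fields in $\ker P$, and $Ef=Nf$. Sort the terms of $f$ by the image $\beta\in H_2(S)$ of the curve class:
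\[
f=\sum_\beta\epsilon^{A\cdot\beta}f_\beta(t).
\]
The divisor equation gives $\partial_\kappa f_\beta=(\kappa\cdot\beta)f_\beta$.

Suppose that $f\neq0$, and choose $f_\beta\neq0$ with $A\cdot\beta$ minimal. Let $\xi$ be the vector field $P(E+\kappa)$ at $\epsilon=0$. Then
\begin{equation}\label{eq:weight}
\xi f_\beta=(N+\kappa\cdot\beta)f_\beta,\qquad N+\kappa\cdot\beta>0,
\end{equation}
since $\kappa$ is nef. At $t=0$ we have $\xi=Py=0$. Let $\Lambda$ be the linear part of $\xi$ there.

Translation by $\alpha\in H^{2k}(S)$ does not change the fibrewise product, so it does not change $P$. Thus $\Lambda\alpha=(1-k)P\alpha$.

For $\gamma\in H_\van$ we have $\Lambda\gamma=(\partial_\gamma P)y-\gamma$. Write $y=Ux$ with $x\in\ker P$. Two lines of a fibre pass through a general point, so $h\star h=h^2+2$. Modulo $H^{>0}(S)H_\amb$ we therefore have
\[
x\equiv\tfrac1{16}\,y\star y\equiv\tfrac14h^2+\tfrac12,\qquad\mu x\equiv-1.
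\]
As $\gamma\star x=0$, equation \eqref{eq:dU} gives $(\partial_\gamma U)x=\gamma\star\mu x=-\gamma$. Differentiate $PU=UP$, apply the result to $x$, and pair with $\gamma'\in H_\van$. Since $U\gamma'=0$ and $P\gamma'=\gamma'$, we find
\[
\big((\partial_\gamma P)y,\gamma'\big)=-\big((\partial_\gamma U)x,\gamma'\big)=(\gamma,\gamma').
\]
So $\Lambda\gamma\in H_\amb$.

The lowest Taylor term of $f_\beta$ is invariant under translation by $\ker P$ and by $1$. It is thus a non-zero polynomial on $(H(S)\oplus H_\van)/\CC1$. We have just seen that the endomorphism induced by $\Lambda$ on this space is triangular, with eigenvalues $0$ and $-1$. Its eigenvalues on polynomials are at most $0$. This contradicts \eqref{eq:weight}.
\end{proof}

\subsection{The middle lattice}\label{sec:lattice}

Write $K_k=K(S)\otimes\cO(kh)\subset K(X)$. The sublattice $K_0\oplus K_1$ is admissible. Let
\[
\cA=\{F\in K(X):\chi(K_0\oplus K_1,F)=0\}.
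\]

\begin{lemma}\label{lem:atom}
If $X$ is tame then $\cA$ is one of its lattice atoms.
\end{lemma}

\begin{proof}
Take a small general $\theta$. By \eqref{eq:type} in the Appendix, the growth filtration at a generic point near the origin refines the three-step filtration at the origin. The latter is therefore admissible. By Lemma \ref{lem:split} its middle piece is a lattice atom. By \eqref{eq:schur} and the proof of Lemma \ref{lem:indep}, this piece is isomorphic to the quotient of $K(X)$ by its intersection with $W_4\oplus W_{-4}$.

Let $F=G\otimes\cO(kh)$ with $G\in K(S)$, and let $\alpha\in H(S)$. Retaining the variable $q$, formulas \eqref{eq:test} and \eqref{eq:J} give
\[
(s_F^\circ,\alpha)=z^{\deg\alpha-2}\int_S\alpha\,z^{\lambda-\kappa}\,\hG_S\Ch(G)\sum_{d\geq0}\Res_{s\approx-d}\frac{\prod_i\Gamma(s+v_i)}{\Gamma(2s+\lambda)}\,w^{-s},
\]
where $w=qz^{-2}e^{-2\pi\ii k}$. By the duplication formula, the sum is a multiple of a Meijer function $G^{4,0}_{2,4}(4w)$. It is $O(|w|^C|e^{-4\sqrt w}|)$ for $\arg w$ near $0$ \cite[Section 5.7]{Lu}. Differentiating in $\log q$ and using Cauchy's estimates, we get the same bound for the pairings with $h\star\alpha$ and $h\star h\star\alpha$. The pairings with $H_\van$ vanish. So the bound holds for $s_F^\circ$ itself.

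Take $k=0$ on the ray $\theta$, and $k=-1$ on the ray $\theta+\pi$. In both cases $s_F^\circ$ decays exponentially. Hence $K_0\subset W_4$ and $K_{-1}\subset W_{-4}$, and by dimension they span these spaces. The atom is $K(X)/(K_{-1}\oplus K_0)$, and twisting by $\cO(h)$ identifies it with $\cA$.
\end{proof}

Every lattice has a Serre operator $T$, defined by $\chi(F,G)=\chi(G,TF)$. So it has an intrinsic quadratic form
\[
\phi(F)=\chi\big(F,(T-1)^2F\big).
\]
For a surface $\Sigma$, the operator $T$ on $K(\Sigma)$ is the twist by $K_\Sigma$, and $\phi(\cO_\Sigma)=K_\Sigma^2$.

Let $Q\cong\PP^1\times\PP^1$ be a smooth fibre of $\pi$. If $F\in\cA$ then $\chi(\cO_Q,F|_Q)=\chi(\cO_Q(h),F|_Q)=0$. So $F|_Q$ is an integer combination of $\cO(-1,0)$ and $\cO(0,-1)$. By \eqref{eq:hodge}, $c_1(F)|_Q$ is proportional to $h$. Thus
\begin{equation}\label{eq:a}
F|_Q=a(F)\,\big(\cO(-1,0)+\cO(0,-1)\big),\qquad a(F)\in\ZZ.
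\end{equation}
The function $a$ is not zero, because $\cO_Q(-h)$ is not in the span of $\cO_Q$ and $\cO_Q(h)$.

\begin{lemma}\label{lem:phi}
On $\cA$ we have $\phi(F)=2\kappa^2\,a(F)^2$.
\end{lemma}

\begin{proof}
Let $\iota:X\to\PP(V)$ be the inclusion and let $F,G\in\cA$. By adjunction and the projective bundle formula, $\iota_*F$ is a $K(S)$-combination of $\cO(-2h)$ and $\cO(-h)$. Hence
\[
F-F(-y)=\iota^*\iota_*F\in K_{-2}\oplus K_{-1}.
\]
Serre duality gives $\chi(G,K_{-2}\oplus K_{-1})=0$. Therefore
\[
\chi(F,G)=\chi(G,F(\kappa-y))=\chi(G,F(\kappa)),
\]
so $T$ is the twist by $\kappa$. Now $(\cO(\kappa)-1)^2=\kappa^2[\cO_Q]$, and $\chi(F|_Q,F|_Q)=2a(F)^2$.
\end{proof}

\subsection{The Proof of Theorem \ref{thm:main}}

The integral Hodge conjecture holds in degree four for quadric fibrations over surfaces \cite[Corollary 8.2]{CTV}. So (2) gives a multisection of odd degree, and Springer's theorem then gives (3). A quadric with a rational point is rational, so (3) implies (1). This is the argument of \cite{HPT}.

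Suppose that $X$ is rational. By the Corollary and Lemma \ref{lem:atom}, $\cA\cong K(\Sigma)$ with $\dim\Sigma\leq2$. Since $\rk\cA\geq\dim H(S)\geq3$, the variety $\Sigma$ is a surface. The Hodge structures agree, so $p_g(\Sigma)=h^{3,1}(X)$. Moreover $\rk\cA=e(X)-2e(S)$. Noether's formula for $\Sigma$ and for $S$, together with \eqref{eq:hodge} and \eqref{eq:e}, gives
\begin{align*}
K_\Sigma^2+8h^{1,0}(\Sigma)&=12+12p_g(\Sigma)-\rk K(\Sigma)\\
&=24+6\,\delta\cdot\kappa-2e(S)-2\delta\cdot(2\delta+K_S)=2\kappa^2.
\end{align*}
Hence $K_\Sigma^2\leq2\kappa^2$.

As $\kappa^2>0$, Lemma \ref{lem:phi} shows that $\phi$ is not identically zero, so $K_\Sigma^2\neq0$. Let $F\in\cA$ correspond to $\cO_\Sigma$. Then
\[
0\neq2\kappa^2\,a(F)^2=K_\Sigma^2\leq2\kappa^2,
\]
and so $a(F)=\pm1$. Now $F$ is a Hodge class because $\cO_\Sigma$ is. The second Chern class of any lift of $F$ to $K^0_{\mathrm{top}}(X)$ is therefore an integral Hodge class. By \eqref{eq:a} its degree on $Q$ is $a(F)^2=1$. This proves (2). \qed

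\begin{remark}
Let $Y\subset\PP^7$ be a smooth intersection of three quadrics and $\ell\subset Y$ a line. The pairs consisting of a quadric in the net and a plane on it through $\ell$ form a smooth quadric surface bundle over $\PP^2$. It is birational to $Y$ and has discriminant of degree eight. So $Y$ is rational exactly when this bundle has a rational section.
\end{remark}

\begin{remark}
Nefness of $\kappa$ was used in Lemma \ref{lem:split}, and bigness to recover $a$ from the Euler form. For a plane sextic discriminant $\kappa=0$, and the second step fails. This leaves room for the rational cubic fourfolds of \cite{ABBV}. The argument says nothing about stable rationality, since it needs the centres of the blow-ups to have dimension at most two.
\end{remark}

\section*{Appendix: Convergence of Formal Isomorphisms}

\begin{proposition*}
In the setting of Iritani's theorem, the product for $\tY$ converges near the origin if and only if that for $Y'$ does, and then the change of variables converges. Suppose that this is so, and let $\Psi^{\circ,\theta}$ be the Borel sum of $\Psi^\circ$ in a general direction $\theta$. For all small $(\epsilon,t)$, the flat extension of $\Psi^{\circ,\theta}$ tends to an invertible matrix as $z\to0$ along $\arg z=\theta$. The neighbourhood can be chosen locally uniformly in $\theta$.
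\end{proposition*}

Let $R$ and $R'$ be the solutions of \eqref{eq:R} for $\tY$ and $Y'$. Then
\begin{equation}\label{eq:birk}
R'\,\Psi^\circ R^{-1}=\Psi,
\end{equation}
because $R'\Psi^\circ$ and $\Psi R$ solve the same equations in $\epsilon$ and $t$ with the same initial value. The solution is unique since $A$ is nilpotent. The flat extension in the Proposition is $R'\Psi^{\circ,\theta}R^{-1}$.

\subsection*{A1. Two estimates}

At the origin, the connection of $Y'$ is a direct sum of regular singular connections twisted by exponentials $e^{-u/z}$. The connection of $\tY$ is formally isomorphic to it. The formal isomorphisms $\Psi^\circ=\sum\psi_jz^j$ and $(\Psi^\circ)^{-1}$ between these two convergent systems are therefore Borel summable in all but finitely many directions \cite{Ba}. In particular, for some $\rho>0$,
\begin{equation}\label{eq:gevrey}
|\psi_j|\leq Cj!\,\rho^{-j},
\end{equation}
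and likewise for the inverse.

Next suppose that a product converges at a limit point, and write $R=\sum R_kz^{-k}$. We claim that for every $\eta>0$, on a small enough neighbourhood of the origin,
\begin{equation}\label{eq:type}
|R_k|\leq\eta^k/k!,
\end{equation}
and likewise for $R^{-1}$. Along the segment $x\mapsto(x\epsilon,xt)$, $0\leq x\leq1$, equation \eqref{eq:R} reads
\[
x\partial_xR_k=-[A,R_{k-1}]-c(x)R_{k-1},\qquad|c(x)|\leq c_0x,
\]
where $c_0$ is as small as we please. So $R_k$ is a sum of at most $2^k$ iterated integrals, in which each step applies either $\operatorname{ad}A$ or $c$. The first step applies $c$, and $(\operatorname{ad}A)^N=0$ for some $N$. At least $i/N$ of the first $i$ steps therefore apply $c$, and the $i$th integration gains a factor $N/i$. This gives $|R_k|\leq C^kc_0^{k/N}/k!$. The argument for $R^{-1}$ is the same.

\subsection*{A2. Convergence}

Suppose that the product for $Y'$ converges; the other direction is symmetric. Use $(\epsilon,\bar t)$ as co-ordinates and write $R^{-1}=1+B$. Let $[\,\cdot\,]_-$ and $[\,\cdot\,]_+$ denote the parts with negative and with non-negative powers of $z$. By \eqref{eq:birk}, $[R'\Psi^\circ(1+B)]_-=0$. Equivalently,
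\begin{equation}\label{eq:fixed}
[\Psi^\circ B]_-=-(R')^{-1}\Big[R'\,[\Psi^\circ(1+B)]_+\Big]_-.
\end{equation}
Consider the Banach space of series $B=\sum_{k\geq1}B_kz^{-k}$ with $\|B\|=\sum|B_k|\,k!\,(2/\rho)^k$.

By \eqref{eq:gevrey} and the inequality $j!\,k!\leq(j+k)!$, the operator $B\mapsto[\Psi^\circ B]_-$ is bounded. So is its inverse $B\mapsto[(\Psi^\circ)^{-1}B]_-$.

Now consider the right-hand side. Since $(j+k)!\leq2^{j+k}j!\,k!$, the coefficient of $z^j$ in $[\Psi^\circ(1+B)]_+$ is at most $C(1+\|B\|)\,j!\,(2/\rho)^j$. By \eqref{eq:type}, the coefficient of $z^{-k}$ in its product with $R'$ is at most $C'(1+\|B\|)\,\eta^k/k!$ for small $\eta$. Multiplication by $(R')^{-1}$ replaces $\eta$ by $2\eta$. Thus the right-hand side of \eqref{eq:fixed} is an affine function of $B$, of norm $O(\eta)(1+\|B\|)$. It is holomorphic in $(\epsilon,\bar t)$ and vanishes at the origin.

A Neumann series now solves \eqref{eq:fixed} holomorphically near the origin. The formal solution is unique, so it converges. By \eqref{eq:R}, we have $\partial_aB_1=a\star$ and $t=B_1(1)$. Hence $t$ is a convergent function of $(\epsilon,\bar t)$, with invertible Jacobian, and the product for $\tY$ converges.

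\subsection*{A3. Summation}

Write $\Psi^{\circ,\theta}=\psi_0+\int_0^{e^{\ii\theta}\infty}e^{-\zeta/z}\widehat\Psi(\zeta)\,d\zeta$. After decreasing $\rho$, the Borel transform $\widehat\Psi$ is holomorphic and of exponential growth within distance $\rho$ of the ray. So $|\widehat\Psi^{(m)}(\zeta)|\leq Cm!\,\rho^{-m}e^{C|\zeta|}$ on the ray, locally uniformly in $\theta$. Integration by parts gives
\[
z^{-m}\Psi^{\circ,\theta}=\sum_{j\leq m}\psi_jz^{j-m}+\int_0^{e^{\ii\theta}\infty}e^{-\zeta/z}\widehat\Psi^{(m)}(\zeta)\,d\zeta.
\]
Substitute this in $R'\Psi^{\circ,\theta}R^{-1}$, expanding $R'$ and $R^{-1}$ in powers of $z^{-1}$. By \eqref{eq:type}, the coefficients accompanying $z^{-m}$ have total size at most $(2\eta)^m/m!$.

For small $\eta$, the integrals sum to the Laplace transform of a function bounded by $Ce^{C|\zeta|}$, which is $O(z)$ along the ray. The other terms sum to a holomorphic function of $\epsilon$, $t$ and $z^{-1}$. Its Taylor series in $(\epsilon,t)$ is the part of \eqref{eq:birk} with non-positive powers of $z$, namely $\Psi|_{z=0}$. So this function is independent of $z$ and is invertible near the origin. The Proposition follows. \qed

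\end{document}
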